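# Global ℓ₀-gradient minimization, exact bisection and node-weighted Steiner trees: approximation schemes in planar graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time approximation scheme (PTAS) for the global minimum of the ℓ₀-gradient (Potts) model on planar and bounded-genus graphs, with arbitrary nonnegative data terms and jump weights. The best previous ratio was 2. The same method gives a PTAS for planar minimum bisection with exact balance, where the best ratio was O(log n), and for planar node-weighted Steiner tree, where it was 2.4. All three follow from a guillotine decomposition theorem for vertex-weighted graphs on surfaces.

## 1. Introduction

Zhang, Xiu and Qi [1] study the composite cardinality problem

$$\min_x\ f(x)+g(Ax)+\sum_i\lambda_i\,\mathbf 1[(Bx)_i\ne0].\tag{P}$$

Their main examples take $B$ to be a discrete gradient. They prove convergence to local minimizers, which gives no bound on the objective value. In denoising, for example, the best constant image is always a local minimizer.

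We ask how close a polynomial-time algorithm can come to the *global* minimum. For unrestricted (P), even a factor $n^{1-\varepsilon}$ is impossible unless P = NP. This follows from Hair and Sahai's theorem on sparsest vectors in real subspaces [2], by guessing a coordinate and fixing it to 1. We show that for the basic two-dimensional imaging models, every factor $1+\varepsilon$ is attainable.

### Previous results

To our knowledge, the best known polynomial-time ratios were as follows.

| Problem on planar graphs | Previous ratio | This paper |
|---|---|---|
| Potts model (uniform metric labeling) | 2 [3, 4] | $1+\varepsilon$ |
| Minimum bisection, exact balance | $O(\log n)$ [5, 6] | $1+\varepsilon$ |
| Node-weighted Steiner tree | 2.4 [7] | $1+\varepsilon$ |

Schemes were known for some relaxations and special cases.

- Planar multiway cut, a special Potts model, has a PTAS [8].
- The maximization version of planar labeling has a PTAS [9]. Its error is not controlled by the minimum energy.
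- Fox, Klein and Mozes [10] gave a bicriteria scheme for bisection, which may miss the balance by $\varepsilon n$ vertices.
- Byrka et al. [11] gave a PTAS for a special case of node-weighted Steiner tree and recorded the general case as open.

Edge-weighted network design can also be approached through low-treewidth metric embeddings; see Le [12]. For Steiner problems, our claim of novelty concerns node weights.

### New results

Throughout, *genus* means Euler genus and $g$ is a fixed bound on it. Input numbers are rational, $|I|$ is the input length, and $0<\varepsilon\le1$.

A *labeling instance* has variables $v$, a finite label set $\Lambda$, and *factors* $f$, which are nonempty sets of variables. Its energy is

$$E(x)=\sum_v\varphi_v(x_v)+\sum_f\theta_f(x|_f).$$

Each $\theta_f$ is given by its maximum and a list of the tuples where it is smaller, with their values. Put

$$w_f=\max\theta_f-\min\theta_f,\qquad J(y)=\sum_{f:\ y|_f\text{ is not constant}}w_f .$$

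We allow a fixed number $d$ of constraints $\sum_v q_{v,i}(x_v)=k_i$, with nonnegative integer data written in unary.

**Theorem 1.** Suppose the instance is feasible and its variable–factor incidence graph has genus at most $g$. In time $|I|^{O(1/\varepsilon)}$ one can find a feasible $x$ such that

$$E(x)\le E(y)+\varepsilon J(y)\quad\text{for every feasible }y.$$

For a labeling of a graph, let $\|\nabla x\|_0$ count the edges whose ends have different labels. Pixel grids are planar, and periodic pixel grids have genus at most 2.

**Corollary 2 (imaging).** Let $G$ have genus at most $g$.

**(a) Denoising and segmentation.** For arbitrary $\varphi_v,\lambda_{uv}\ge0$, there is a PTAS for

$$\min_{x\in\Lambda^V}\ \sum_v\varphi_v(x_v)+\sum_{uv\in E(G)}\lambda_{uv}\mathbf 1[x_u\ne x_v].$$

The same holds for the isotropic ℓ₀ penalty on a pixel grid. It also holds for real labels in an interval with absolute loss, and for real vector labels in a box with squared loss.

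**(b) Jump budget.** Given $s\ge 0$, one can find in time $|I|^{O(1/\varepsilon)}$ an $x$ with $\|\nabla x\|_0\le(1+\varepsilon)s$ and

$$\sum_v\varphi_v(x_v)\le\min_{\|\nabla y\|_0\le s}\sum_v\varphi_v(y_v).$$

**(c) Deblurring.** On a rectangular grid, let $\rho_v(x)\in[0,\Delta]$ depend only on an $h\times h$ window containing $v$. For fixed $h$ and $\Delta/\lambda$, there is a PTAS for minimizing $\sum_v\rho_v(x)+\lambda\|\nabla x\|_0$ over $\Lambda^V$.

**(d) Linear measurements.** Let $\Lambda\subset\mathbb Q$ be finite, $R(x)=\|Ax-\xi\|^2$, and $\delta<1/3$. Suppose that $(1-\delta)\|z\|^2\le\|Az\|^2\le\|z\|^2$ whenever $\|\nabla z\|_0\le2(1+\varepsilon)s$. From a constant image $x^0$, $k$ calls to (b) produce $x^k$ with at most $(1+\varepsilon)s$ jumps and

$$R(x^k)\le\frac{1+\delta}{1-3\delta}\min_{y\in\Lambda^V,\ \|\nabla y\|_0\le s}R(y)+\Big(\frac{2\delta}{1-\delta}\Big)^kR(x^0).$$

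**Corollary 3 (cuts).** On graphs of genus at most $g$, edge-weighted minimum bisection has a PTAS with exact balance. So does partitioning into a fixed number of parts of prescribed sizes. So does node-weighted multiway cut.

**Theorem 4 (Steiner trees).** Let $G$ have genus at most $g$ and vertex weights $w\ge0$. Given $T\subseteq V$ and $k$, the minimum weight of a connected set containing at least $k$ vertices of $T$ can be $(1+\varepsilon)$-approximated in time $|I|^{O(1/\varepsilon)}$. The case $k=|T|$ is node-weighted Steiner tree.

### Method

The usual planar framework first computes a light subgraph, called a spanner, that contains a near-optimal solution. This reroutes boundaries, which changes data terms and destroys exact balance.

We leave the optimal solution in place and add a cheap set of paths to it. The enlarged solution decomposes along separators with short descriptions, and a dynamic program searches over all such separators.

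The charging idea comes from Mitchell's Euclidean guillotine subdivisions [13]. The recursion through Sperner's lemma follows Pilipczuk–Siebertz [14] and Dujmović et al. [15]. The new ingredient is the choice of paths. Each follows a shortest-path tree only until it can reach the current boundary along a level set that meets the unknown solution a bounded number of times.

## 2. The decomposition theorem

We identify a path with its vertex set. A vertex set is *connected* if it induces a connected graph. We write $\partial S$ for the set of vertices outside $S$ that have a neighbor in $S$.

**Definition.** Let $G=(V,E)$ have vertex weights $w\ge0$, let $N\subseteq V$, and let $m\ge1$ be an integer. An *$(N,m,c)$-decomposition* consists of a tree decomposition of $G$ and a cover of $V$ by sets called *pieces*. Each piece is declared *paid* or *free*, and the following must hold.

1. Each paid piece is disjoint from all other pieces. The union $D$ of the paid pieces satisfies $w(D)\le c\,w(N)/m$.
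2. Each free piece contains at most $m$ vertices of $N$.
3. Each bag is a union of at most $c$ pieces.

**Theorem 5.** Let $c=36+6g$. Given a vertex-weighted graph $G$ of genus at most $g$, one can compute in polynomial time a family $\mathcal A$ of vertex sets with the following property. For every $N$ and $m$:

- **(a)** $G$ has an $(N,m,c)$-decomposition with pieces in $\mathcal A$ whose free pieces are paths of $G$.
- **(b)** $G$ has an $(N,m,c)$-decomposition with pieces in $\mathcal A$ whose paid pieces are paths of $G$.

The family $\mathcal A$ does not depend on $N$. In applications, $N$ describes the unknown optimal solution.

### 2.1 Levels

Let $H$ be a connected $n$-vertex graph with weights $w\ge0$ and a root $r$. Let $b(v)$ be the least weight of an $r$–$v$ path, not counting $w(r)$. Fix a shortest-path tree. The *root path* of $v$ is the tree path from $r$ to $v$.

Put $a(r)=0$. For $v\ne r$ put

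$$a(v)=b(v)-w(v)=b(\operatorname{parent}v)=\min_{u\sim v}b(u).$$

For $t\ge0$, define

$$L_t=\{v:b(v)\le t\},\qquad V_t=\{v:a(v)\le t<b(v)\}.$$

The following facts are immediate.

- **(F1)** $L_t$ is connected and contains $r$, and $V_t=\partial L_t$.
- **(F2)** If $t<b(x)$, the root path of $x$ has exactly one vertex $x[t]$ in $V_t$. Earlier vertices lie in $L_t$, and later vertices $u$ have $a(u)>t$. If $t\ge b(x)$, the path misses $V_t$.
- **(F3)** If $v$ is a proper ancestor of $x$, and $x'$ equals or is adjacent to $x$, then $b(v)\le b(x')$.
- **(F4)** $\int_0^\infty|S\cap V_t|\,dt=w(S\setminus\{r\})$ for every vertex set $S$.

The values of $b$ cut $[0,\infty)$ into at most $n$ *elementary intervals*, each closed on the left and open on the right. On each of them $V_t$ is constant. For each such interval, fix a forest $F_t$ consisting of a spanning tree of every component of $H[V_t]$.

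A *vertical path* is a subpath of a root path. A *horizontal path* is a path in some $F_t$, or any single vertex. There are $O(n^3)$ paths of these two kinds.

Now fix $N$ and $m$. A component of $H[V_t]$ is *light* if it contains at most $m$ vertices of $N$.

### 2.2 Two topological lemmas

In this subsection and the next, $H$ is a triangulation of the sphere.

**Lemma 6.** If $K$ is a component of $H-L_t$, then $K\cap V_t$ is a component of $H[V_t]$.

*Proof.* Both $K$ and its complement are connected, so the edges between them form a cycle in the dual graph. Consecutive edges of this cycle share a triangle. Their ends in $K$ are therefore equal or adjacent. By (F1), these ends are exactly the vertices of $K\cap V_t$, so this set is connected. Finally, any vertex of $V_t$ with a neighbor in $K$ belongs to $K$. ∎

**Lemma 7.** Let $S_1,\dots,S_j$, with $1\le j\le3$, be disjoint, connected and pairwise adjacent, and let $S$ be their union. Let $C$ be a component of $H-S$ adjacent to every $S_i$. Give $S_i$ color $i$, and color $C$ arbitrarily with $1,\dots,j$. Then some $j$-clique in $C\cup S$ meets $C$ and has all $j$ colors.

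*Proof.* The case $j=1$ is trivial. For $j=2$, either $C$ contains a bichromatic edge, or $C$ has a single color and we take an edge to the set $S_i$ of the other color.

Let $j=3$. Give each other component of $H-S$ the color of one $S_i$ adjacent to it. Define a *junction* to be either a component of $H-S$ adjacent to all three $S_i$, or a face with a vertex in each $S_i$. There are at most two junctions. Otherwise, inserting a vertex in each junction face would give a planar graph with a $K_{3,3}$ minor.

There is a cycle made of three nonempty paths, one in each $S_i$. It bounds two open discs, and each junction lies in one of them. By Sperner's lemma, each disc contains a face with all three colors.

Such a face either is a junction or meets a component $C'$ of $H-S$ in that disc. In the latter case $C'$ is a junction, by hypothesis if $C'=C$ and by its coloring otherwise. So each disc contains exactly one junction. In the disc containing $C$, the three-colored face must therefore meet $C$. ∎

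### 2.3 The main construction

**Proposition 8.** $H$ has an $(N,m,36)$-decomposition in which paid pieces are vertical paths, free pieces are horizontal paths, and $w(D)\le6w(N)/m$.

*Proof.* We partition $V(H)$ into connected *clusters*, one at a time. Each cluster is a union of at most nine pieces. The first cluster is the free piece $\{r\}$.

Let $U$ be the union of the clusters built so far. We maintain two invariants:

- $U$ is connected.
- For each component $C$ of $H-U$, the clusters adjacent to $C$ are pairwise adjacent.

Take such a component $C$, with adjacent clusters $S_1,\dots,S_j$. Since $H$ has no $K_5$ minor, $j\le3$. We will construct a nonempty connected cluster $Y\subseteq C$ adjacent to every $S_i$. This preserves both invariants.

**Step 1: legs.** An *exit* from $v\in C$ is a horizontal path inside $C$ that starts at $v$, contains at most $m$ vertices of $N$, and ends at a vertex with a neighbor in $U$. Call $v$ *shallow* if it has an exit, and *deep* otherwise. Every vertex of $C$ adjacent to $U$ is shallow, and so is every vertex on an exit. Fix one exit for each shallow vertex.

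We will use the following observation twice.

> **(★)** If $v$ is deep, every path in $F_t$ from $v$ to $U\cup\partial U$ contains more than $m$ vertices of $N$.

Otherwise the path, stopped at its first vertex adjacent to $U$, would be an exit.

For $x\in C$, walk from $x$ toward the root, and let $s(x)$ be the first shallow vertex met, possibly $x$ itself. Since $r\in U$, this vertex exists and the walk to it stays in $C$. The *stem* of $x$ consists of the vertices strictly between $x$ and $s(x)$. All of them are deep. The *leg* of $x$ is the connected set formed by $x$, its stem, and the exit of $s(x)$.

Color $x$ by an index $i$ such that this exit ends next to $S_i$. Apply Lemma 7, and let $X$ be the part of the resulting clique that lies in $C$. The union of the legs of the vertices of $X$ is connected and adjacent to every $S_i$.

**Step 2: shortening the legs.** Call a level $t$ *bad* if the stem of some $x\in X$ meets a light component of $H[V_t]$. If no level is bad, let $Y$ be the union of the legs.

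Otherwise let $t$ be the least bad level. It exists because the bad levels form a union of elementary intervals. Choose $x\in X$ and a vertex $v$ of its stem lying in a light component $Q$ of $H[V_t]$. Let $K$ be the component of $H-L_t$ containing $v$. By Lemma 6, $K\cap V_t=Q$.

By (★), $Q$ misses $U\cup\partial U$. The set $U$ is connected and contains $r$, while every path from $K$ to $r$ meets $Q$. Hence $K$ misses $U$, and so $K\subseteq C$. Vertices of $K\setminus Q$ have all their neighbors in $K$. Thus **no vertex of $K$ is adjacent to $U$**.

Every $u\in K\setminus Q$ is deep. Indeed $a(u)>t$, so any horizontal path from $u$ avoids $L_t$ and stays in $K$.

By (F3), $t<b(v)\le b(x')$ for all $x'\in X$. The tree path from $v$ to $x$ avoids $L_t$, and $X$ is a clique, so $X\subseteq K$. This has two consequences.

- No vertex of $X$ is adjacent to $U$. So the whole clique lies in $C$, and all $j$ colors occur on $X$.
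- For each $x'\in X$ we have $x'[t]\in Q$. All later vertices on the root path of $x'$ lie in $K\setminus Q$ and are deep. Hence $s(x'[t])=s(x')$.

Let $Y$ consist of the legs of the vertices $x'[t]$ for $x'\in X$, together with at most two paths of $F_t$ that connect these vertices. These *connectors* lie in $Q$, so each has at most $m$ vertices of $N$. The exits are unchanged, so $Y$ is connected and adjacent to every $S_i$.

The new stems are subsets of the old stems and lie in $L_t$. They therefore meet only levels below $t$, none of which is bad. In both cases we have shown:

> **(★★)** The stems used in $Y$ consist of deep vertices and meet no light component at any level.

**Step 3: pieces and bags.** Two stems that meet coincide from that point toward the root. So the union of the stems splits into at most three disjoint vertical paths. These are the paid pieces of $Y$.

The free pieces are the exits, the connectors if there are any, and singletons for starting vertices not otherwise covered. There are at most nine pieces in all. Stems miss the exits because exit vertices are shallow. They miss the connectors because $L_t\cap V_t=\emptyset$.

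Start with the bag $\{r\}$. For each step, create the bag $Y\cup S_1\cup\dots\cup S_j$ and attach it to the bag of the step that created the component $C$. That parent bag contains all the $S_i$. Every edge from $Y$ to an earlier cluster ends in some $S_i$. So these bags form a tree decomposition, and each is a union of at most 36 pieces.

**Step 4: the paid weight.** Fix $t$. By (F2), each cluster has at most three paid vertices in $V_t$. Choose one from each cluster that has any, and call the resulting set $R$.

By (★★), the tree of $F_t$ containing a vertex $v\in R$ has more than $m$ vertices of $N$. By adding one vertex at a time, we can grow a subtree $T_v\ni v$ with exactly $\lceil m/2\rceil$ vertices of $N$.

Suppose $T_u$ and $T_v$ share a vertex of $N$, where the cluster of $u$ was built before that of $v$. Then the $v$–$u$ path in $F_t$ has at most $2\lceil m/2\rceil-1\le m$ vertices of $N$. When the cluster of $v$ was built, $v$ was deep and $u$ belonged to $U$. This contradicts (★).

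The sets $T_v\cap N$ are therefore disjoint, and

$$|D\cap V_t|\le3|R|\le\frac6m\,|N\cap V_t|.$$

Since $r\notin D$, integrating over $t$ and using (F4) gives $w(D)\le6w(N)/m$. ∎

### 2.4 Reducing the genus

This subsection is not needed for planar graphs. Call a closed walk *essential* if its homology class over $\mathbb Z/2$ is nonzero.

**Lemma 9.** Let $H$ triangulate a closed connected surface of positive genus. There are at most six pieces whose union contains the vertices of an essential cycle and which satisfy the following.

- The free pieces are horizontal paths with at most $m$ vertices of $N$.
- The paid pieces are vertical paths, disjoint from all other pieces, of total weight at most $2w(N)/m$.

*Proof.* Suppose first that a light component of some $H[V_t]$ contains an essential cycle. Then one of its fundamental cycles with respect to $F_t$ is essential. The vertex set of that cycle is a single admissible free piece.

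Assume now that no light component contains an essential cycle. Fundamental cycles generate homology. So for some edge $xy$, the closed walk $W$ formed by $xy$ and the root paths of $x$ and $y$ is essential. Put $\tau=\min(b(x),b(y))$. Call a level $t<\tau$ *thin* if $|N\cap V_t|\le m$.

*Claim: if $t$ is thin, then $x[t]$ and $y[t]$ lie in the same component of $H[V_t]$.*

Let $Q$ be the component of $x[t]$, and let $\Phi$ be the set of edges between $Q$ and $L_t$. By (F1), each face contains zero or two edges of $\Phi$. Joining their midpoints gives disjoint closed curves. Sliding along the edges of $\Phi$ deforms each curve into a closed walk in the light component $Q$. Each curve is thus null-homologous modulo 2, and crosses $W$ an even number of times. But if $y[t]\notin Q$, then $W$ uses an edge of $\Phi$ exactly once, by (F2). This proves the claim.

Let $t_1<\dots<t_k$ be the left endpoints of the elementary intervals of thin levels. Define *rungs* $R_i$ with ends $x_i,y_i$ as follows:

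- $R_0=\{r\}$, with $x_0=y_0=r$.
- For $1\le i\le k$, $R_i$ is the path in $F_{t_i}$ from $x_i=x[t_i]$ to $y_i=y[t_i]$.
- $R_{k+1}$ is the edge $xy$, with $x_{k+1}=x$ and $y_{k+1}=y$.

Let $W_i$ be the closed walk formed by $R_i$, $R_{i+1}$, and the tree paths $x_i$–$x_{i+1}$ and $y_i$–$y_{i+1}$. Modulo 2 we have $W=\sum_i W_i$, so some $W_i$ is essential.

Pay for the interior vertices of its two tree paths. By (F3), they lie only in levels below $\tau$. They lie in no thin level, since otherwise they would be rung ends on their respective root paths. So any level with a paid vertex has at most two paid vertices and more than $m$ vertices of $N$. The weight bound follows from (F4).

The paid vertices miss $R_0,\dots,R_k$. They form a union of two vertical paths, which splits into at most three disjoint vertical paths. Take $R_i$ and $R_{i+1}$ as free pieces, replacing $R_{k+1}$, if it occurs, by singletons for its unpaid ends. This gives at most six pieces. Finally, an essential closed walk contains an essential cycle. ∎

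### 2.5 Proof of Theorem 5

We use induction on the genus. For a fixed surface, embeddability can be tested and an embedding found in polynomial time [16].

Add a vertex joined to one vertex of each component of $G$. This does not change the genus. Take a cellular embedding of minimum genus. In a face with boundary walk $v_1\dots v_\ell$, insert a new cycle $u'_1u_1\dots u'_\ell u_\ell$. Join $u'_i$ to $v_i$, join $u_i$ to $v_i$ and $v_{i+1}$, and join the new cycle to a new central vertex. Doing this in every face gives a triangulation $H$ that contains $G$ as an induced subgraph.

We treat (a) and (b) separately and take the union of the two resulting families. Pieces of $H$ give pieces of $G$ by intersection with $V$, and empty pieces are discarded.

- For (a), give the new vertices weight 0. They then lie in no $V_t$. So a horizontal path with at least two vertices is a path of $G$.
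- For (b), give the new vertices weight $6w(V)+1$. By the weight bounds in Proposition 8 and Lemma 9, they are never paid. So paid pieces are paths of $G$.

If $G$ is planar, take the intersections with $V$ of all vertical and horizontal paths. Proposition 8 gives the required decompositions.

Otherwise, also enumerate every union $Z$ of at most six such paths for which $G-Z$ has smaller genus. Add the recursively computed family of each $G-Z$. For fixed $g$, this takes polynomial time.

Given $N$ and $m$, let $Z$ be the union of the pieces from Lemma 9. An essential cycle is nonseparating, so cutting along it and capping the holes lowers the genus. Thus $G-Z$ is one of the enumerated graphs. Take its $(N\setminus Z,m,c-6)$-decomposition, add the pieces of $Z$, and add $Z\cap V$ to every bag. This is the required decomposition. ∎

## 3. Optimizing over an unknown decomposition

The next lemma is a dynamic program in the style of Bouchitté and Todinca [17].

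Suppose each vertex of a graph $G$ has an explicit finite set of *states*. Each state has a cost and a *counter* in $\mathbb Z_{\ge0}^d$, written in unary, with $d$ fixed. Each edge has a compatibility relation. A *configuration* assigns states to all vertices, compatibly on every edge.

Let $\mathcal S$ be a list of pairs $(\beta,\sigma)$, where $\beta\subseteq V$ and $\sigma$ is a configuration of $G[\beta]$. A configuration $\sigma^*$ of $G$ is *captured* if some tree decomposition of $G$ has $(\beta,\sigma^*|_\beta)\in\mathcal S$ for every bag $\beta$.

**Lemma 10.** In time polynomial in the input, including $\mathcal S$, one can do the following. For every vector $q$ that is the total counter of a captured configuration, find a configuration with total counter $q$ that costs no more than any captured configuration with that total.

*Proof.* Add the empty pair to $\mathcal S$. A *subproblem* is a pair $(C,\sigma|_{\partial C})$, where $(\beta,\sigma)\in\mathcal S$ and $C$ is a component of $G-\beta$. For each subproblem and each counter total, store the cheapest assignment found on $C$ that is compatible internally and with the boundary states.

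Process the subproblems $(C,\tau)$ in order of increasing $|C|$. Try every $(\beta',\sigma')\in\mathcal S$ such that

$$\partial C\subseteq\beta',\qquad\sigma'|_{\partial C}=\tau,\qquad\beta'\cap C\ne\emptyset.$$

Each component $C'$ of $G[C\setminus\beta']$ is a component of $G-\beta'$. So $(C',\sigma'|_{\partial C'})$ is a smaller subproblem. Combine $\sigma'|_{C\cap\beta'}$ with the stored assignments for these components, one component at a time, keeping the cheapest result for each counter total.

Every edge meeting $C$ lies inside $\beta'$ or meets exactly one $C'$, so the combined assignment is compatible. At the end, combine the components of $G$ in the same way. The running time is polynomial.

Let $\sigma^*$ be captured, and fix a tree decomposition witnessing this. Let $C$ be a component of $G-\beta$, where $\beta$ is a bag or is empty. We show by induction on $|C|$ that the entry with the boundary states and counter total of $\sigma^*$ costs no more than $\sigma^*|_C$.

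The bags meeting $C$ form a subtree. Let $\beta'$ be the one nearest to $\beta$, or any one of them if $\beta$ is empty. Every vertex of $\partial C$ lies in $\beta$ and in some bag meeting $C$, and hence lies in $\beta'$. So the algorithm tries $(\beta',\sigma^*|_{\beta'})$. The induction hypothesis for the remaining components gives the bound. ∎

## 4. Labeling, imaging and cuts

**Proof of Theorem 1.** Let $G$ be the incidence graph. Give each factor $f$ weight $w_f$, and each variable weight $1+\sum_fw_f$. Compute $\mathcal A$ by Theorem 5, and put $m=\lceil c/\varepsilon\rceil$.

The states of a variable are its labels, with their given costs and counters. A factor has counter zero and two kinds of states:

- The listed tuples and the constant tuples. Such a state costs its value under $\theta_f$ and is compatible only with the matching labels.
- A state $\bot$. It costs $\max\theta_f$ and is compatible with everything.

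The variable labels $x$ of any configuration have $E(x)$ at most the cost of that configuration.

A *pattern* on $P\in\mathcal A$ is an assignment of one of two forms.

1. $P$ consists of factors, all in state $\bot$.
2. A set $P_0\subseteq P$ of at most $m$ vertices has arbitrary states, and $G[P\setminus P_0]$ has at most $m+1$ components. Each component has a single label $\ell$: its variables have state $\ell$, and its factors have the constant tuple $\ell$.

Let $\mathcal S$ consist of all consistent, compatible unions of at most $c$ patterns. It can be listed in time $|I|^{O(m)}$. Apply Lemma 10 with the prescribed counter total.

Fix a feasible $y$, and let $N$ be the set of factors on which $y$ is not constant. Then $w(N)=J(y)$. Theorem 5(a) gives a decomposition with $w(D)\le\varepsilon J(y)$. In particular, $D$ contains no variable.

Define $\sigma^*$ as follows. Each variable $v$ gets $y_v$. A factor $f$ gets $\bot$ if $f\in D$ or if $y|_f$ is not one of its states, and otherwise gets $y|_f$. This configuration has the prescribed counter total and costs at most $E(y)+w(D)$.

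On a paid piece, $\sigma^*$ has form 1. A free piece $P$ is a path that misses $D$ and has at most $m$ vertices of $N$. On it, $\sigma^*$ has form 2 with $P_0=P\cap N$. So $\sigma^*$ is captured, and the output satisfies $E(x)\le E(y)+\varepsilon J(y)$. ∎

**Proof of Corollary 2.**

**(a)** Use one factor per edge. The incidence graph is then a subdivision of $G$, and $J(y)\le E(y)$. For the isotropic penalty, use the factors $\{(i,j),(i+1,j),(i,j+1)\}$, truncated at the border and charged when they are not constant. Each can be drawn inside its own grid cell or along its border edge, so the genus does not increase.

For real labels, let $\xi_v$ be the data and let $\Pi$ be the projection onto the interval or box. Consider a maximal set $S$ on which an optimal image takes one value. Changing this common value creates no new jumps.

For absolute loss, a projected median is an optimal value on $S$. So $\Lambda=\{\Pi\xi_v\}$ suffices.

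For squared loss we use the sampling argument of [18]. If the data on $S$ have mean $\mu$ and variance $\sigma^2$, then the value $p$ costs $|S|(\sigma^2+\|p-\mu\|^2)$. The average $\mu'$ of $\lceil1/\varepsilon\rceil$ independent samples from these data satisfies $\mathbb E\|\mu'-\mu\|^2\le\varepsilon\sigma^2$. In each coordinate,

$$|\Pi\mu'-\mu|\le\max\big(|\Pi\mu-\mu|,\ |\mu'-\mu|\big).$$

So some $\Pi\mu'$ costs at most $1+\varepsilon$ times the optimum on $S$. Let $\Lambda$ consist of the projected averages of all $\lceil1/\varepsilon\rceil$-tuples of data points. This gives ratio $(1+\varepsilon)^2$ in time $|I|^{O(1/\varepsilon^2)}$.

**(b)** Repeat the proof of Theorem 1 with one factor of weight 1 per edge. Its states are the constant tuples and $\bot$, all of cost zero. Use one counter for the number of $\bot$ states. If $y$ has at most $s$ jumps, then $\sigma^*$ has counter at most $(1+\varepsilon)s$ and costs exactly $\sum_v\varphi_v(y_v)$. Return the cheapest configuration found with counter at most $(1+\varepsilon)s$.

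**(c)** Tile the image by $h\times h$ blocks. Treat each block as a variable with label set $\Lambda^{h\times h}$, padding incomplete blocks with dummy pixels that occur in no term. The factors are the $2\times2$ groups of adjacent blocks, truncated if there is only one block row or column. The incidence graph is planar.

Assign each data term and each edge term to one group containing it. Then $w_f\le4h^2(\Delta+2\lambda)$.

Extend an optimal image $y$ to each dummy pixel by copying a real pixel of the same block. A nonconstant factor then contains a jump of $y$, and each jump lies in at most four groups. Hence

$$J(y)\le16h^2(\Delta/\lambda+2)\,E(y).$$

Rescale $\varepsilon$ and apply Theorem 1.

**(d)** We use the standard majorization argument for iterative hard thresholding. Given the current iterate $x$, the function

$$M(z)=R(z)+\|z-x\|^2-\|A(z-x)\|^2$$

is separable, because its quadratic part is $\|z\|^2$. Apply (b) to $M$ to obtain the next iterate $x^+$. Put $\kappa=2\delta/(1-\delta)$. For every $y\in\Lambda^V$ with at most $s$ jumps,

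$$R(x^+)\le M(x^+)\le M(y)\le R(y)+\tfrac{\delta}{1-\delta}\|A(y-x)\|^2\le(1+\kappa)R(y)+\kappa R(x).$$

Iterate, and note that $(1+\kappa)/(1-\kappa)=(1+\delta)/(1-3\delta)$. ∎

**Proof of Corollary 3.** For partitioning, use one label per part, zero unary costs, and the edge factors from Corollary 2(a). Prescribe the size of each part with a counter. Then $E=J$ is the cut weight, and Theorem 1 applies.

For node-weighted multiway cut, the terminals are undeletable and pairwise nonadjacent. Make each edge a variable whose labels are the terminals. Use large unary costs to force the edges at a terminal to carry its label. Make each nonterminal, nonisolated vertex a factor on its incident edges, costing its weight when it is not constant.

The incidence graph is a subgraph of a subdivision of $G$. The nonconstant vertices of any labeling separate the terminals. Conversely, given a separating set, give each remaining component the label of its terminal, or an arbitrary label if it has none. Give each edge the label of the component it touches, or an arbitrary label if it touches none. Then only deleted vertices can be nonconstant. So the two problems have the same optimum, and Theorem 1 applies. ∎

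## 5. Node-weighted Steiner trees

**Proof of Theorem 4.** Guess a vertex $\rho$ of an optimal solution. Compute $\mathcal A$, and put $m=\lceil c/\varepsilon\rceil$.

A state of $v$ is either *out* or a triple $(P,i,e)$. Here $P\ni v$ is a singleton or a connected member of $\mathcal A$, and one of the following holds:

- $i=0$, $\rho\in P$, and $e$ is empty.
- $1\le i\le|V|$, and $e=(u,u')$ is an edge with $u\in P$ and $u'\notin P$.

A triple costs $w(v)$ and has counter $\mathbf 1[v\in T]$. The state *out* has cost and counter zero.

On each edge $uv$, in both orientations, impose two rules whenever $u$ has state $(P,i,e)$.

1. If $v\in P$, then $v$ has the same state.
2. If $e=(u,v)$, then $v$ has a triple with second entry $i-1$.

Since $P$ is connected, rule 1 forces all of $P$ to share the state. By rule 2 and induction on $i$, the vertices that are not *out* form a connected set.

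A *pattern* on a member of $\mathcal A$ either gives all its vertices the same state, or gives all but at most $m$ of them the state *out*. Let $\mathcal S$ consist of the consistent, compatible unions of at most $c$ patterns. Then $|\mathcal S|\le|I|^{O(m)}$. Apply Lemma 10, and return the cheapest configuration found with counter at least $k$.

Let $N\ni\rho$ be an optimal solution, and take the decomposition from Theorem 5(b). Let $S$ be the component of $G[N\cup D]$ containing $N$. Then $w(S)\le(1+\varepsilon)w(N)$.

Paid pieces are connected. So $S$ is partitioned into *cells*: some of the paid pieces, and the singletons of $N\setminus D$. Contract the cells and take a spanning tree rooted at the cell of $\rho$. Give the vertices of a cell $P$ the state $(P,i,e)$, where $i$ is its depth and $e$ is an edge to its parent cell. Give all other vertices the state *out*.

This is a configuration of cost $w(S)$ with counter at least $k$. It is constant on each paid piece. On a free piece, the vertices that are not *out* lie in $N$, so there are at most $m$ of them. The configuration is therefore captured, and the output costs at most $w(S)$. ∎

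## 6. Limits

The exponents in our running times are large. The results settle polynomial-time approximability and do not provide a practical solver. Two natural strengthenings of Corollary 2(a) are false unless P = NP.

- **A fully polynomial scheme.** Planar multiway cut is NP-hard even with unit weights [19], and it is a special case.
- **Three dimensions with arbitrary weights.** Any Potts instance on vertices $1,\dots,n$ can be encoded in the $n\times n\times2$ grid. Use heavy edges to tie together row $i$ of one layer and column $i$ of the other, and put $\varphi_i$ on one of these pixels. For $i<j$, put $\lambda_{ij}$ on the interlayer edge at $(i,j)$. Give all other edges weight zero. The problem on these grids is thus APX-hard, because multiway cut in general graphs is [19].

Nonlocal operators, such as the sparse-angle Radon transform in [1], are covered only when they satisfy the hypothesis of Corollary 2(d).
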